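\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}
\def\la{\lambda}\def\La{\Lambda}\def\al{\alpha}\def\om{\omega}\def\eps{\varepsilon}
\def\Ca{{\mathcal C}}\def\Sk{{\mathcal S}}\def\1{{\bf 1}}
\def\End{{\rm End}}\def\Hom{{\rm Hom}}\def\ch{{\rm ch}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Dynkin diagrams for ribbon categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A semisimple ribbon category has highest weights if its simple objects are labelled by a free commutative monoid, of finite or infinite rank, and the twist singles out $V_{\la+\mu}$ as the leading term of $V_\la\otimes V_\mu$. We attach a Dynkin diagram to every such category and prove that each of its components is of finite type or is $A_\infty$. If there are finitely many components, the category is a product of HOMFLY and Kauffman skein categories and of a category with the fusion rules of a semisimple group. The fusion rules are not prescribed, and nothing is assumed about the growth of tensor powers.
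\end{abstract}
\maketitle

Suppose that the simple objects $V_\la$ of a semisimple ribbon category are labelled by the sums of certain fundamental weights, of which there may be infinitely many. We say that the category has highest weights if $V_{\la+\mu}$ occurs once in $V_\la\otimes V_\mu$ and dominates the other summands, as measured by the twist; the precise conditions are in Definition \ref{hw}. Representations of a simple quantum group at generic $q$ form such a category, of finite rank. The HOMFLY and Kauffman skein categories are examples of infinite rank. Their fundamental objects are labelled by columns of boxes, and $\dim\End(V^{\otimes n})$ grows factorially.

Reconstruction theorems for tensor categories usually start from a known Lie group and its fusion rules. This was done for $SL(N)$ by Kazhdan and Wenzl \cite{KW}, for orthogonal and symplectic groups by Tuba and Wenzl \cite{TW}, and for $G_2$ by Martirosyan and Wenzl \cite{MW1,MW2}. Other results start from an object with very small tensor powers \cite{MPS1,MPS2}. Behind them lies the question which fusion rules can occur at all. It is most delicate in infinite rank. Further series, parallel to the two skein theories, have been proposed for the exceptional groups \cite{De1,MST}, and there are many symmetric categories of superexponential growth \cite{De2,HS}.

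Here we answer this question for categories with highest weights. Every such category has a Dynkin diagram, and the only possible infinite component is $A_\infty$ (Theorem \ref{dynkin}). Assume that there are finitely many components. Our main result, Theorem \ref{main}, says that the finite ones together give the fusion rules of a semisimple group. An infinite component gives a Kauffman category if it is fixed by duality, and a pair of dual infinite components gives a HOMFLY category. These pieces split off as tensor factors. So within this class the two classical skein theories are the only new factors in infinite rank. In particular, the class contains no interpolation of the $G_2$, $F_4$ or $E_8$ series (Corollary \ref{series}). The factor of finite rank is determined here only at the level of fusion rules.

The starting point is the determinant of a braid acting on a multiplicity space. Vafa \cite{Va} and Anderson and Moore \cite{AM} used it to prove that twists in a modular category are roots of unity, see also \cite{Et}, and it is used in \cite[Section 3]{MW1} to find the braid eigenvalues for $G_2$. We read their identity as saying that the twist is a differential operator of order two on the fusion ring, with the simple objects as eigenfunctions. We then treat it like the radial Laplacian of a compact group. The expansion at infinity is modelled on Harish-Chandra series \cite{HO}, and the use of the Casimir eigenvalue on Kac's proof of the character formula \cite{Kc}. The list of diagrams comes from subadditive functions as in \cite{HPR}, and skein relations are recognized as in \cite{KW,TW,MPS1}.

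Section 1 contains the definitions and the differential operator. The examples are described in Section 2. In Section 3 we construct Levi rings, characters and simple roots from the axioms, and determine the possible diagrams. The classification is carried out in Section 4.

\section{Basic definitions}

\subsection{The twist as a differential operator}
Throughout, $\Ca$ is a semisimple ribbon category over $\C$ with simple unit, in which every object has finite length; see \cite{Tu}. We denote its braiding by $c$ and its twist by $\theta$. We write $c^2_{X,Y}=c_{Y,X}c_{X,Y}$, so that $\theta_{X\otimes Y}=c^2_{X,Y}(\theta_X\otimes\theta_Y)$.

Let $A$ be the quotient of $\C^*$ by the roots of unity. It is a $\Q$-vector space, which we write additively, and $\bar z\in A$ denotes the class of $z$. For simple $X$ put $C(X)=\bar\theta_X$. On the fusion ring $R$ we define maps with values in $R\otimes A$ by
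$$D[X]=C(X)[X],\qquad \Gamma(f,g)=D(fg)-D(f)g-fD(g).$$

\begin{lemma}\label{vafa}
We have $\Gamma(f,gh)=\Gamma(f,g)h+\Gamma(f,h)g$ and $\Gamma(f^*,g^*)=\Gamma(f,g)^*$.
\end{lemma}

\begin{proof}
For objects $X,Y$ and simple $W$, the coefficient of $[W]$ in $\Gamma([X],[Y])$ is the class of the determinant of $c^2_{X,Y}$ on $\Hom(W,X\otimes Y)$. Now
$$c^2_{X,Y\otimes Z}=(c_{Y,X}\otimes 1)(1\otimes c^2_{X,Z})(c_{X,Y}\otimes 1).$$
Taking determinants on $\Hom(W,X\otimes Y\otimes Z)$ gives the first identity. The second holds because $\theta_{X^*}=\theta_X$.
\end{proof}

\subsection{Highest weights}
Let $I$ be any set and $\La$ the free abelian group with basis $\om_i$, $i\in I$. We write $\la=\sum\la_i\om_i$, and let $\La^+$ consist of the $\la$ with all $\la_i\ge0$. Suppose that the simple objects of $\Ca$ are labelled as $V_\la$, $\la\in\La^+$, with $V_0=\1$. Put $[\la]=[V_\la]$, $C(\la)=C(V_\la)$, $V_{\la^*}=V_\la^*$ and
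$$b(\la,\mu)=C(\la+\mu)-C(\la)-C(\mu).$$
If $[\nu]$ occurs in $[\la][\mu]$ and $\nu\ne\la+\mu$, we call $\la+\mu-\nu$ a \emph{defect} of the pair $(\la,\mu)$. Let $Q_+$ be the monoid generated by all defects. We write $\nu<\la$ if $0\ne\la-\nu\in Q_+$.

\begin{definition}\label{hw}
We say that $\Ca$ \emph{has highest weights} if the following holds.
\begin{itemize}
\item[(H1)] $[\la+\mu]$ occurs exactly once in $[\la][\mu]$.
\item[(H2)] The group $A$ can be totally ordered so that $C(\nu)<C(\la)$ whenever $\nu<\la$ in $\La^+$.
\item[(H3)] There is a linear map $v:A\to\Q$ such that the form $(\la,\mu)=v(b(\la,\mu))$ is integer valued, and every defect $\beta$ of a pair $(\la,\mu)$ satisfies $(\la,\beta)>0$ and $(\kappa,\beta)\ge0$ for all $\kappa\in\La^+$.
\end{itemize}
\end{definition}

By Lemma \ref{basic}(a), whose proof does not use (H3), the map $b$ extends biadditively to $\La$. So (H3) makes sense. A subscript $v$, as in $C_v$, $D_v$ or $\Gamma_v$, means that $v$ has been applied.

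\subsection{Weight rings}
We will need rings in which finitely many $[\om_i]$ have been inverted. For finite $J\subset I$ let $\La^+_J=\{\la\in\La:\la_i\ge0\text{ for }i\notin J\}$.

\begin{definition}
A \emph{weight ring} is a commutative ring with $\Z$-basis $[\la]$, where $\la$ runs through $\La^+_{I_0}$ for some finite $I_0\subset I$, together with a function $C:\La^+_{I_0}\to A$. We require that $[0]=1$, $C(0)=0$, and that the structure constants $N_{\la\mu}^\nu$ are non-negative. We also require a ring involution $[\la]\mapsto[\la^*]$ with $N_{\la\mu}^\nu=N_{\nu\mu^*}^\la$. Finally, the identities of Lemma \ref{vafa} and (H1)--(H3) must hold, with $\La^+_{I_0}$ in place of $\La^+$.
\end{definition}

\begin{lemma}\label{basic}
In a weight ring, let $P$ be a product of basis elements $[\mu_1],\dots,[\mu_n]$. Let $P_{ij}$ be the product with the $i$-th and $j$-th factor omitted, and put $\mu=\sum\mu_i$.

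(a) $[\mu]$ occurs once in $P$, and all other constituents are smaller. The map $b$ is biadditive. Hence $C$ extends to $\La$ with $C(\la+\kappa)=C(\la)+C(\kappa)+b(\la,\kappa)$.

(b) We have
\begin{equation}\label{pairs}
D(P)-C(\mu)P=\sum_{i<j}\sum_\nu N_{\mu_i\mu_j}^\nu\bigl(C(\nu)-C(\mu_i+\mu_j)\bigr)[\nu]P_{ij}.
\end{equation}
Every constituent of $P$ other than $[\mu]$ occurs in some $[\nu]P_{ij}$, where $[\nu]$ occurs in $[\mu_i][\mu_j]$ and $\nu\neq\mu_i+\mu_j$.

(c) The map $\la\mapsto\la^*$ is additive and preserves $b$.

(d) If $\beta$ is a defect of $(\la,\kappa)$, then $\la+\la^*-\beta\in Q_+$.
\end{lemma}

\begin{proof}
By (H2), the negative of a defect is never in $Q_+$. So $<$ is a partial order, and the first claim follows from (H1). Comparing leading coefficients in $\Gamma([\mu_1],[\mu_2][\mu_3])$ shows that $b$ is biadditive.

As $\Gamma$ is a biderivation, $D(P)=\sum_iC(\mu_i)P+\sum_{i<j}\Gamma([\mu_i],[\mu_j])P_{ij}$. This gives \eqref{pairs}. By (H2), every constituent of $P$ other than $[\mu]$ has a nonzero coefficient on its left side, which proves (b).

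For constituents $[\nu]$ of $[\la][\kappa]$, the quantity $C(\nu)-C(\la)-C(\kappa)$ is unchanged under $*$, because $\Gamma$ commutes with $*$. By (H2) it attains its maximum $b(\la,\kappa)$ only at $\nu=\la+\kappa$. This gives (c). For (d), note that $[\kappa]$ occurs in $[\la+\kappa-\beta][\la^*]$.
\end{proof}

\section{The examples}

\subsection{Quantum groups}
Let $\mathfrak g$ be simple and $q$ not a root of unity. The twist on the simple $U_q\mathfrak g$-module $V_\la$ is $q^{\langle\la,\la+2\rho\rangle}$, and the defects are sums of positive roots. Conditions (H1)--(H3) are standard facts here, with $\bar q>0$ and $v(\bar q)$ a suitable positive integer.

\subsection{Skein categories}\label{skein}
Let $q,a,z\in\C^*$ with $\bar q\neq0$. In both of the following constructions we pass to the additive idempotent completion, and denote the single strand by $Y$.

The \emph{HOMFLY category} consists of framed oriented tangles modulo the relation $(c-zq)(c+zq^{-1})=0$ for the crossing $c=c_{Y,Y}$. The positive curl is $za$, and the circle is $(a-a^{-1})/(q-q^{-1})$. The parameter $z$ merely rescales the crossings.

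The \emph{Kauffman category} consists of framed unoriented tangles modulo
\begin{equation}\label{kauff}
c-\eta c^{-1}=(q-\eta q^{-1})(1-\eta E),\qquad cE=a^{-1}E,
\end{equation}
where $E$ is the cup-cap and the circle has the value forced by these relations. The two signs $\eta=\pm1$ give the Dubrovnik and the Kauffman normalization. They differ by rescaling crossings and cups with fourth roots of unity, see \cite[Section 1.1]{MPS1}.

For the following facts see \cite[Theorem 1.5]{Br} and \cite{We,BB}. We write $|\la|$ for the number of boxes of a Young diagram and ${\rm ct}(\la)$ for the sum of their contents.

\begin{theorem}\label{known}
Assume that $\bar q$ and $\bar a$ are linearly independent. Then both categories are semisimple.

(a) The simple objects of the HOMFLY category are labelled by pairs $(\la^+,\la^-)$ of Young diagrams. Tensoring with $Y$ adds a box to $\la^+$ or removes one from $\la^-$, and dually for $Y^*$. With $N=|\la^+|+|\la^-|$ and $\delta=|\la^+|-|\la^-|$, the class of the twist is
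$$\delta^2\bar z+N\bar a+2\bigl({\rm ct}(\la^+)+{\rm ct}(\la^-)\bigr)\bar q.$$

(b) The simple objects of the Kauffman category are labelled by Young diagrams $\la$, and the class of the twist is $|\la|\bar a+2\,{\rm ct}(\la)\bar q$.
\end{theorem}

These categories have highest weights. Diagrams are added row by row, so the fundamental weights are the columns. A tensor product is computed by cancelling boxes between the two factors and applying the Littlewood--Richardson rule to what remains. So the partial sums of the rows of a defect are non-negative, and the lower terms have fewer boxes or are lower in dominance order. One obtains (H2) by making $\bar a$ infinitely larger than $\bar q>0$, and (H3) by taking $v(\bar q)>0$.

\section{Characters and roots}

\subsection{Preparations}
Let $R$ be a weight ring and $J\supset I_0$ a finite subset of $I$. Put $x=\sum_{j\in J}\om_j$ and call $s(\mu)=(x,\mu)\in\Z$ the \emph{slope} of $\mu$. By (H3), slopes define a multiplicative filtration of $R$, and $[x][\mu]=[x+\mu]$ in the associated graded ring. The \emph{Levi ring} $K=K_J$ is obtained from this graded ring by inverting $[x]$. It has the basis $[\mu]$, $\mu\in\La_J^+$, and its defects are the defects of $R$ of slope zero.

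Let $\hat K$ be the ring of series $\sum_{s\le s_0}f_s$, where $f_s\in K\otimes\Q$ has slope $s$. Let $\hat R$ be the corresponding completion of $R[[x]^{-1}]\otimes\Q$. Its associated graded ring is $K\otimes\Q$. A statement holds \emph{up to depth $d$} if it holds after discarding all terms whose slope is more than $d$ below the leading one.

The operator $D$ has order two and preserves the filtration. So it extends to $\hat R$ and induces an operator $D_K$ of order two on $K$. We have $D_K[\mu]=C(\mu)[\mu]$ for all $\mu\in\La^+_J$, since the corresponding identity for $nx+\mu$ is polynomial in $n$ and holds for large $n$. Let $\Gamma_K$ be the associated biderivation. For $j\in J$, the derivation $\Gamma_K([\om_j],\cdot)/[\om_j]$ multiplies $[\mu]$ by $b(\om_j,\mu)$. Hence
\begin{equation}\label{neutral}
b(\om_j,\beta)=0\quad\text{for $j\in J$ and every defect $\beta$ of $K_J$.}
\end{equation}
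Adding a large multiple of $x$ to all weights, we see that $K$ inherits (H1)--(H3). It is not yet clear that $K$ has a duality.

\begin{lemma}\label{finite}
Fix basis elements $[\mu_1],\dots,[\mu_k]$ of $R$ and an integer $d$. There is a finite set $S$, independent of $n$, which contains every $\beta$ with $s(\beta)\le d$ such that $[nx+\sum\mu_i-\beta]$ occurs in $[x]^n[\mu_1]\cdots[\mu_k]$.
\end{lemma}

\begin{proof}
We use induction on $d$, and for fixed $d$ on $k$. The case $d<0$ is empty. If $\beta\ne0$, Lemma \ref{basic}(b) allows us to replace two factors by a constituent of their product with some defect $\beta'$. There are finitely many possibilities, independently of $n$. If one of the two factors is $[x]$, then $s(\beta')\ge1$ by (H3), and $d$ drops. Otherwise $k$ drops.
\end{proof}

\subsection{Characters}

\begin{proposition}\label{char}
The ring $K=K_J$ is a weight ring. There is a ring homomorphism $\ch=\ch_J:R\to K$, commuting with $*$ and $\Gamma$, with the following properties.

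(a) For fixed $\mu\in\La_J^+$ and large $n$, the multiplicity of $[nx+\nu]$ in $[nx+\mu][\la]$ equals that of $[\nu]$ in $[\mu]\,\ch[\la]$, for all $\nu$. In particular, $\ch[\la]-[\la]$ is a sum of terms $[\la-\beta]$, where $\beta$ is a defect of $(nx,\la)$.

(b) There is a series $m\in\hat K$ with leading term $1$, non-negative coefficients and support in $-Q_+$, such that $\ch$ carries $D$ to $mD_Km^{-1}$. Consequently $m^{-1}\ch[\la]$ involves only $[\nu]$ with $\nu\le\la$ and $C(\nu)=C(\la)$. The only such $\nu$ which labels a basis element of $R$ is $\la$.

(c) For finite $J'\supset J$, the composite of the character maps $R\to K_J\to K_{J'}$ is $\ch_{J'}$.
\end{proposition}

\begin{proof}
\emph{Step 1: Construction.} There is a unique $y\in\hat R$ with leading term $[x]$ and
\begin{equation}\label{eik}
\Gamma_v(y,y)=(x,x)y^2.
\end{equation}
Indeed, replacing $y$ by $y(1+u)$, with $u$ of slope $-d<0$, changes $\Gamma_v(y,y)/y^2$ by $-2du$ plus lower terms. So \eqref{eik} can be solved slope by slope.

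The derivation $\partial=\Gamma_v(y,\cdot)/y$ preserves the filtration and acts on the graded piece of slope $s$ by the scalar $s$. Hence every element of that piece lifts uniquely to an eigenvector of $\partial$ with eigenvalue $s$. This gives a ring isomorphism $\ch:\hat R\to\hat K$ with $\ch(y)=[x]$. We use it to regard $D$ and $\partial$ as operators on $\hat K$.

\emph{Step 2: The limit.} Fix $\mu\in\La_J^+$ and put $f_{n,\mu}=y^{-n}\ch[nx+\mu]$ for large $n$. We claim that up to any given depth these series lie in a finite dimensional space independent of $n$. Choose $n_0$ such that $[n_0x+\mu]\in R$. By Lemma \ref{finite}, up to depth $d$ the product $[x]^{n-n_0}[n_0x+\mu]$ in $R$ equals $[nx+\mu]$ plus a combination of terms $[nx+\nu]$, with $\nu$ in a fixed finite set and $s(\nu)<s(\mu)$. By induction on $d$, we can express $[nx+\mu]$ up to depth $d$ through finitely many products $[x]^{n-n_1}[n_1x+\nu]$ with $n_1$ and $\nu$ fixed. As $\ch[x]=y(1+u)$ with $u$ of negative slope, the claim follows.

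Write $D_v(y)/y=C_v(x)+w$, where $w$ has negative slope. By \eqref{eik},
$$D_v(y^nf)=y^n\Bigl(D_vf+n\,\partial f+\bigl(nC_v(x)+nw+\tbinom n2(x,x)\bigr)f\Bigr).$$
Since $C_v(nx+\mu)=C_v(\mu)+ns(\mu)+nC_v(x)+\binom n2(x,x)$, the eigenvalue equation for $[nx+\mu]$ says that $f=f_{n,\mu}$ satisfies
$$(\partial-s(\mu)+w)f=-\tfrac1n\,(D_v-C_v(\mu))f.$$
At depth $d>0$ the operator $\partial-s(\mu)$ is the scalar $-d$. By the claim and induction on $d$, the series $f_{n,\mu}$ therefore converge coefficientwise as $n\to\infty$. The limit is the unique solution of $(\partial-s(\mu)+w)f=0$ with leading term $[\mu]$. If $m$ denotes the solution for $\mu=0$, this limit is $m[\mu]$.

\emph{Step 3: Proof of (a).} Write $[nx+\mu][\la]=\sum_\nu N_n(\nu)[nx+\nu]$. If $N_n(\nu)\ne0$, then $[nx+\mu]$ occurs in $[nx+\nu][\la^*]$, so $s(\nu)\ge s(\mu)-s(\la^*)$. By Lemma \ref{finite}, $\nu$ lies in a fixed finite set. In the identity
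$$f_{n,\mu}\,\ch[\la]=\sum_\nu N_n(\nu)f_{n,\nu}$$
we let $n\to\infty$. By descending induction on the slope, each $N_n(\nu)$ converges to the coefficient of $[\nu]$ in $[\mu]\,\ch[\la]$. These numbers are integers, so they are eventually constant. This proves (a), and shows that $\ch(R)\subset K$.

\emph{Step 4: Proof of (b).} By (a), $f_{n,\mu}$ has non-negative integer coefficients and support in $\mu-Q_+$. Hence $m$ has the stated properties, and up to any given depth $f_{n,\mu}=m[\mu]$ for large $n$. Up to that depth,
$$y^{-n}D(y^nm[\mu])=C(nx+\mu)\,m[\mu]$$
for large $n$. Both sides are polynomial in $n$, so the identity holds for $n=0$. Thus $D=mD_Km^{-1}$. It follows that $m^{-1}\ch[\la]$ is an eigenvector of $D_K$ with eigenvalue $C(\la)$, and the last assertion of (b) is (H2). Conjugation by $m$ does not change the second order part of an operator. So $\ch$ carries $\Gamma$ to $\Gamma_K$.

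\emph{Step 5: Duality.} By (a) and reciprocity in $R$, multiplication by $\ch[\la^*]$ on $K$ is the transpose of multiplication by $\ch[\la]$. Separating slopes, we see that the transpose of multiplication by $[\la]$ is multiplication by a component of $\ch[\la^*]$. The transpose of multiplication by $[x]$ is its inverse. So transposition defines a ring involution $*$ of $K$, with non-negative integer matrix. Such an involution permutes the basis. It satisfies reciprocity, reverses slopes and commutes with $\ch$. Finally,
$$\Gamma_K\bigl((\ch[\la])^*,(\ch[\mu])^*\bigr)=\Gamma_K(\ch[\la],\ch[\mu])^*.$$
The terms of lowest slope give the same identity for $[\la]$ and $[\mu]$. These elements generate $K$ together with $[x]^{-1}$, so $\Gamma_K$ commutes with $*$. Hence $K$ is a weight ring.

\emph{Step 6: Proof of (c).} Let $x'$ belong to $J'$. The composite is a ring homomorphism which commutes with $\Gamma$ and sends $[\la]$ to $[\la]$ plus terms of smaller $x'$-slope. It extends to an isomorphism of the completions for $J'$. The preimage of $[x']$ solves \eqref{eik}, so this isomorphism is the one constructed in Step 1.
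\end{proof}

To distinguish it from the duality of $R$, we write the duality of $K_J$ as $[\mu]\mapsto[\tau_J\mu]$. By Lemma \ref{basic}(c), $\tau_J$ is an additive isometry of $\La$. It preserves $\La_J^+$, and $\tau_J\om_j=-\om_j$ for $j\in J$.

\subsection{Simple roots}
From now on $R$ is the fusion ring of a category $\Ca$ with highest weights.

\begin{proposition}\label{roots}
For each $j\in I$ there is a defect $\al_j$ of $(\om_j,\om_j)$ such that
$$b(\om_i,\al_j)=0\ \text{ for } i\ne j,\qquad C(-\al_j)=0.$$
Its $j$-th coordinate $k_j$ is $1$ or $2$, and its other coordinates are $\le0$. If $k_j=2$, then $[2\om_j-\al_j]$ occurs only once in $[\om_j]^2$.
\end{proposition}

\begin{proof}
Put $\om=\om_j$, and let $J$ be a finite set not containing $j$. In $K_J$, the elements $[\om]^2$ and $[\om][\tau_J\om]$ have the same sum of squared multiplicities, by reciprocity. The second is not $1$, since $\om+\tau_J\om\neq0$. So $[\om]^2\ne[2\om]$ in $K_J$. As $(\om,\om)$ has only finitely many defects, one of them is orthogonal to all $\om_i$ with $i\neq j$. Among these choose $\beta$ with $(\om,\beta)$ minimal. By \eqref{neutral}, $b(\om_i,\beta)=0$ for $i\ne j$. The coordinates of $\beta$ are bounded above by those of $2\om$.

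Let $M_n\ge1$ be the multiplicity of $[n\om-\beta]$ in $[\om]^n$, for $n\ge2$. If $\beta_j=2$, then $[2\om-\beta]$ is invertible in $K_J$, where $J$ is the support of $2\om-\beta$. Reciprocity in $K_J$ then gives $M_2=1$.

Now compare the coefficients of $[n\om-\beta]$ in \eqref{pairs}. A defect $\beta'$ of $(\om,\om)$ contributes only if $\beta-\beta'\in Q_+$. By minimality this element is then orthogonal to every $\om_i$, so it is zero by (H3). With $\ell=b(\om,\beta)$ and $\gamma=C(-\beta)$ we obtain
\begin{equation}\label{Mn}
M_n\,(n\ell-\gamma)=\tbinom n2M_2\,(2\ell-\gamma).
\end{equation}
Here $v(\ell)>0$, and the case $n=3$ shows that $v(\gamma)\ne2v(\ell)$. So for large $n$ the integers $M_n$ are the values of a rational function of $n$, which must be a polynomial. Hence $v(\gamma)=v(\ell)$ or $v(\gamma)=0$.

In the first case $M_3=\frac32M_2$, and \eqref{Mn} gives $\gamma=\ell$. This means $C(\om-\beta)=C(\om)$, so $\om-\beta\notin\La^+$ by (H2). Then $\beta_j=2$ and $M_2=1$, which is absurd. In the second case $M_3=2M_2$, and \eqref{Mn} gives $\gamma=0$. By (H2), $-\beta\notin\La^+$, so $\beta_j\ge1$. We take $\al_j=\beta$.
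\end{proof}

Put $\ell_j=b(\om_j,\al_j)$ and $l_j=v(\ell_j)>0$. Then
\begin{equation}\label{pairing}
b(\al_j,\kappa)=\kappa_j\ell_j\qquad(\kappa\in\La).
\end{equation}
So the form $(\ ,\ )$ is nondegenerate, and $\al_j$ spans the vectors orthogonal to all $\om_i$, $i\ne j$. The coroot $\al_j^\vee(\kappa)=2(\al_j,\kappa)/(\al_j,\al_j)=2\kappa_j/k_j$ is integer valued. The numbers $a_{ij}=\al_i^\vee(\al_j)$ form a symmetrizable generalized Cartan matrix with finitely many nonzero entries in each row and column. Its diagram is the \emph{Dynkin diagram} of $\Ca$.

\subsection{Restriction of diagrams}
We denote by $A_\infty$ the simply laced path which is infinite in one direction.

\begin{theorem}\label{dynkin}
Every component of the Dynkin diagram of a ribbon category with highest weights is a finite Dynkin diagram or $A_\infty$.
\end{theorem}

\begin{proof}
Fix $j$, let $\kappa=\om_j+\om_j^*$, and put $u(i)=(\om_i,\kappa)/l_i$. As $\kappa$ is a defect of $(\om_j,\om_j^*)$, we have $u\ge0$ and $u(j)>0$. Expanding $\al_i$ in fundamental weights and using \eqref{pairing} gives
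$$\sum_ka_{ik}u(k)=\al_i^\vee(\kappa)\ge0,$$
with strict inequality for $i=j$. It follows that $u>0$ on the component of $j$. The same inequalities hold on each finite connected subdiagram containing $j$. An indecomposable generalized Cartan matrix which sends a positive vector to a nonzero non-negative vector is of finite type \cite[Theorem 4.3]{Kc}. So all finite subdiagrams of the component are of finite type. If the component is infinite, it is therefore $A_\infty$, the two-sided path, $B_\infty$, $C_\infty$ or $D_\infty$.

We exclude the last four as in \cite{HPR}. On the two-sided path $u$ is concave and positive, hence constant. In the other three cases, number the infinite leg $1,2,\dots$, starting at the double bond or the branch node. Let $u_0$ be the sum of the terms $-a_{1k}u(k)$ over the remaining nodes. The inequalities say that $u_0,u(1),u(2),\dots$ is concave and that $u_0\ge u(1)$. So this sequence is constant. In all four cases every inequality is an equality, contrary to the one at $j$.
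\end{proof}

\section{The classification}

\subsection{Main result of section}

\begin{theorem}\label{main}
Let $\Ca$ be a semisimple ribbon category with highest weights, whose Dynkin diagram has finitely many components. Then there are ribbon subcategories $\Ca_0,\dots,\Ca_p$ with the following properties.

(a) The tensor product is a monoidal equivalence $\Ca_0\boxtimes\cdots\boxtimes\Ca_p\to\Ca$. The double braiding of simple objects from different factors is a scalar.

(b) $\Ca_0$ has the fusion rules of a connected semisimple group, whose Dynkin diagram is the union of the finite components.

(c) Each of $\Ca_1,\dots,\Ca_p$ is equivalent, as a braided category, to a HOMFLY or a Kauffman category with $\bar q$ and $\bar a$ linearly independent.
\end{theorem}

\subsection{Outline of proof}
1. In infinite rank a defect need not be a sum of simple roots, as the cups and caps of a skein category show. We control such defects by comparing the duality of $\Ca$ with that of a large Levi ring. This splits $\Ca$ into factors.

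2. For the factor of finite rank we derive Weyl's character formula from Proposition \ref{char}.

3. For the end node of an infinite component, the bounds from the first step leave four possible summands in the tensor square. One of them is excluded by computing a twist in two Levi rings.

4. The tensor square then has two or three summands, and we obtain a functor from a skein category. The twists show that it is an equivalence.

\subsection{Behaviour at infinity}
Let $Z_1,\dots,Z_r$ be the infinite components. We number the nodes of $Z_s$ by $1,2,\dots$ and write $\om_k^s$ and $\al_k^s$ for its weights and roots. Put $\om^s_0=0$ and $\eps_k^s=\om_k^s-\om_{k-1}^s$. As $Z_s$ is simply laced, we have $k_j=2$ at all its nodes and $\al_k^s=\eps_k^s-\eps_{k+1}^s$. Moreover $\ell_j$ is constant on $Z_s$; we denote the common value of $l_j$ by $l_s$.

By \eqref{pairing}, the sequence $(\eps_k^s,\kappa)$ is eventually constant for each $\kappa\in\La$. Its limit $h_s(\kappa)$ is linear in $\kappa$ and vanishes on all simple roots. If $\kappa_j^s$ are the coordinates of $\kappa$ on $Z_s$, then
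\begin{equation}\label{omega}
(\om_k^s,\kappa)=k\,h_s(\kappa)+l_s\sum_j\min(j,k)\,\kappa_j^s.
\end{equation}
In particular $h_s\ge0$ on $Q_+$. Put $g_{st}=h_s(\eps_1^t)$. Then $(\eps_i^s,\eps_j^t)=g_{st}+\delta_{st}\delta_{ij}l_s$, so the $r\times r$ matrix $G=(g_{st})$ is symmetric.

\begin{proposition}\label{infinity}
Each $h_t$ vanishes on $Q_+$.
\end{proposition}

\begin{proof}
Let $J$ be finite and $\tau=\tau_J$. Being an automorphism of the monoid $\La_J^+$, the map $\tau$ permutes the $\om_i$, $i\notin J$, modulo the span of the $\om_j$, $j\in J$. Call this permutation $\pi$. As $\tau$ is an isometry, $\tau\al_i$ is proportional to $\al_{\pi(i)}$ for $i\notin J$. So $\pi$ is an automorphism of the graph on $I\setminus J$.

Now let $J$ consist of the first $k$ nodes of every infinite component. Then $\pi$ permutes the $r$ remaining tails. For $j<k$ we have $\tau\al_j^t=-\al_j^t$, and $\al_j^t$ is orthogonal to $\eps_{k+1}^s$. So it is also orthogonal to $\tau\eps_{k+1}^s$. Hence, for each $s$,
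$$\tau\eps_{k+1}^s=\eps_{k+1}^{\pi(s)}-\sum_tp_t\,\om_k^t$$
for some vector $p\in\Z^r$. Since $\tau\om_k^t=-\om_k^t$, the element $\eps_{k+1}^s+\tau\eps_{k+1}^s$ is orthogonal to all $\om_k^t$. With $L={\rm diag}(l_1,\dots,l_r)$ and the standard basis $e_s$ of $\Z^r$, this says
$$(L+kG)\,p=G\,(e_s+e_{\pi(s)}).$$
The matrix $L^{-1}G$ is diagonalizable. An eigenvalue $g$ of it gives the eigenvalue $g/(1+kg)$ of $(L+kG)^{-1}G$, so the latter matrix tends to zero as $k\to\infty$. Since $p$ is integral, $p=0$ for large $k$. Summing over $s$, we find $G(e_1+\dots+e_r)=0$.

Next take $J=\emptyset$. The duality of $\Ca$ permutes the infinite components, say $Z_s\mapsto Z_{s^*}$. The elements $\beta_s=\om_1^s+\om_1^{s^*}$ are defects, so $h_t(\beta_s)\ge0$. The sum of these numbers over $s$ is $2\sum_sg_{ts}=0$. So they all vanish.

Modulo the rational span of the simple roots, every weight is a combination of the $\om_1^s$. Hence $h_t(\la+\la^*)=0$ for all $\la$. For a defect $\beta$ of $(\la,\mu)$, Lemma \ref{basic}(d) now gives $0\le h_t(\beta)\le h_t(\la+\la^*)=0$.
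\end{proof}

\begin{corollary}\label{positive}
For $\beta\in Q_+$, the number $(\om_i,\beta)$ is a linear combination, with strictly positive coefficients, of the coordinates of $\beta$ on the component of $i$. In particular, if these coordinates are all $\le0$, they are all zero.
\end{corollary}

\begin{proof}
For an infinite component use \eqref{omega}. For a finite one, $\om_i$ is a combination with positive coefficients of the simple roots of that component, and we use \eqref{pairing}. The last statement follows from $(\om_i,\beta)\ge0$.
\end{proof}

\subsection{Splitting into factors}\label{split}
By a \emph{block} we mean the union of the finite components, or a set $Z_s\cup Z_{s^*}$. Blocks are stable under duality. For a block $B$, let $\Ca_B$ be spanned by the $V_\la$ with $\la$ supported on $B$.

If $\la$ and $\mu$ are supported on $B$, a defect of $(\la,\mu)$ has coordinates $\le0$ outside $B$. These vanish by Corollary \ref{positive}. So $\Ca_B$ is a ribbon subcategory.

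Now let $\la$ be supported on $B$ and $\mu$ outside $B$. A defect $\beta$ of $(\la,\mu)$ would satisfy
$$0<(\mu,\beta)\le(\mu,\la+\la^*)=0,$$
by (H3), Lemma \ref{basic}(d) and Corollary \ref{positive}. Hence
\begin{equation}\label{simple}
V_\la\otimes V_\mu\cong V_{\la+\mu}.
\end{equation}

\subsection{The finite components}

\begin{proposition}\label{weyl}
If $I$ is finite, then $\Ca$ has the fusion rules of the semisimple group with weight lattice $\La$, simple roots $\al_i$ and simple coroots $\al_i^\vee$.
\end{proposition}

\begin{proof}
By Theorem \ref{dynkin} the form is positive definite, and the reflections $s_i$ generate a finite Weyl group $W$. Write $C_v(\la)=\frac12(\la,\la)+(\la,\rho)$. Then $\al_i^\vee(\rho)=1$, because $C(-\al_i)=0$. The ring $K_I$ is the group ring of $\La$, and we write its basis as $e^\mu$.

Fix $i$ and put $\al=\al_i$. We apply Proposition \ref{char} to the weight ring $K_{I\setminus\{i\}}$, whose defects are positive multiples of $\al$. Let $\ch'$ be its character map to $K_I$. The equation $C_v(\mu-t\al)=C_v(\mu)$ has the solutions $t=0$ and $t=n+1$, where $n=\al^\vee(\mu)$. So part (b) of the proposition gives
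$$\ch'[\mu]=e^\mu\,\frac{1-c_\mu e^{-(n+1)\al}}{1-c_0e^{-\al}}$$
with scalars $c_\mu$. We have $c_0\ne0$, since otherwise $(\ch'[\om_i])^2$ would not contain $e^{2\om_i-\al}$. As $\ch'[\mu]$ is a finite sum, it equals $\sum_{t=0}^nc_0^te^{\mu-t\al}$. Its coefficients are non-negative. The last one is $1$, being the leading coefficient of the dual character. Hence $c_0=1$, and $\ch'[\mu]$ is fixed by $s_i$. By Proposition \ref{char}(c), the image of $\ch=\ch_I$ is $W$-invariant.

The series $m^{-1}$ is supported on the sphere $C_v=0$, so it is a finite sum. Put $\delta=e^\rho m^{-1}$, and let $\Delta$ be the Laplacian, $\Delta e^\mu=(\mu,\mu)e^\mu$. Proposition \ref{char}(b) and $D(1)=0$ give
$$D_vf=\tfrac12\Delta f+(\nabla\log\delta,\nabla f).$$
The last term is therefore $W$-invariant for every character $f$. The $\ch[\om_i]$ are algebraically independent, so their gradients form a basis at a generic point. It follows that $s_i\delta$ and $\delta$ have the same logarithmic derivative. Thus $s_i\delta=\pm\delta$.

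By (H3), $Q_+$ lies in the cone spanned by the simple roots. The part of $m^{-1}$ on the edge through $-\al_i$ is $1\pm e^{-\al_i}$, with the same sign. As $m$ has non-negative coefficients, the sign is $-$. So $\delta\,\ch[\la]$ is $W$-anti-invariant. By Proposition \ref{char}(b), its only strictly dominant term is $e^{\la+\rho}$. This is Weyl's formula for $\ch[\la]$.
\end{proof}

\subsection{The square of an end node}
We fix an infinite component $Z$ and drop it from the notation. Put $Y=V_{\om_1}$.

\begin{proposition}\label{square}
We have $Y\otimes Y\cong V_{2\om_1}\oplus V_{\om_2}$ if $Z$ is not self-dual, and $Y\otimes Y\cong V_{2\om_1}\oplus V_{\om_2}\oplus\1$ if it is.
\end{proposition}

\begin{proof}
Let $V_\nu\subset Y\otimes Y$. By Corollary \ref{positive}, $\nu$ is supported on $Z$. By \eqref{omega} for $\kappa=2\om_1-\nu$ and large $k$, we have $\sum_jj\nu_j\le2$. So $\nu$ is one of $2\om_1$, $\om_2$, $\om_1$, $0$. The first two occur once, by (H1) and Proposition \ref{roots}. The last occurs once if $Y\cong Y^*$, and otherwise not at all.

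Suppose that $\om_1$ occurs. Then $\om_1$ is a defect, so $h(\om_1)=0$ and $(\om_k,\om_1)=l$ for all $k$. Let $J=\{k\}$, where $k=1$ or $2$. By \eqref{omega}, all elements of $Q_+$ have slope in $l\Z$. Write
$$\ch_J[\om_1]=[\om_1]+g+\cdots,\qquad m=1+m_1+\cdots,$$
where $g$ has slope $0$ and $m_1$ has slope $-l$.

The part of slope $l$ of $(\ch_J[\om_1])^2$ is $2[\om_1]g$, and by assumption it contains $[\om_1]$. So $g$ has a term $[\mu]$ such that $[\om_1]$ occurs in $[\om_1][\mu]$. If $\mu\neq0$, then $\mu$ is a defect of $(\om_1,\mu)$ in $K_J$, whence $(\om_1,\mu)\ge l$. But $\om_1-\mu$ is a defect of $(n\om_k,\om_1)$ by Proposition \ref{char}(a), whence $(\om_1,\mu)<(\om_1,\om_1)=l$. So $\mu=0$.

By Proposition \ref{char}(b), $g-m_1[\om_1]$ does not involve $[0]$. Hence $m_1$ involves $[\tau_J\om_1]$. The same proposition for $\la=0$ now gives $C(\tau_J\om_1)=0$.

For $k=1$ we have $\tau_J\om_1=-\om_1$. For $k=2$, the invertible element $[\om_2]$ occurs in $[\om_1]^2$, so $\tau_J\om_1=\om_1-\om_2=\al_1-\om_1$. But
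$$C_v(\al_1-\om_1)-C_v(-\om_1)=C_v(\al_1)-(\om_1,\al_1)=2l-l\ne0.$$
This contradiction finishes the proof.
\end{proof}

\subsection{Skein relations}

\begin{proposition}\label{identify}
Let $B$ be the block containing $Z$. Then $\Ca_B$ is a Kauffman category if $Z$ is self-dual, and a HOMFLY category otherwise. In both cases $\bar q$ and $\bar a$ are linearly independent.
\end{proposition}

\begin{proof}
\emph{The functor.} Let $c=c_{Y,Y}$. By (H2) it has different eigenvalues on $V_{2\om_1}$ and $V_{\om_2}$, and their ratio is not a root of unity. If $Z$ is not self-dual, write them as $zq$ and $-zq^{-1}$, and put $\theta_Y=za$. Evaluation of tangles \cite{Tu} gives a braided functor $F:\Sk\to\Ca_B$ from the HOMFLY category $\Sk$ with these parameters.

If $Z$ is self-dual, a self-duality of $Y$ allows us to evaluate unoriented tangles. The elements $1,c,E$ form a basis of $\End(Y\otimes Y)$, so $c^{-1}=\eta c+\xi+\xi'E$ for some scalars. A quarter turn exchanges $c$ with $c^{-1}$ and $1$ with $E$. This forces $\eta^2=1$ and $\xi'=-\eta\xi$. So \eqref{kauff} holds, with $q$ the eigenvalue on $V_{2\om_1}$ and $\theta_Y=\pm a$. We get a braided functor $F$ from a Kauffman category $\Sk$, which respects twists up to sign. In this case we put $z=1$.

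The object $V_{\om_{k-1}+\om_{k+1}}$ is a summand of $V_{\om_k}^{\otimes2}$, and $V_{\om_{k+1}}$ is a summand of $V_{\om_{k-1}+\om_{k+1}}\otimes V_{\om_{k-1}}^*$. By induction, $Y$ and $Y^*$ generate $\Ca_B$.

\emph{The parameters.} We have $2\ell=C(2\om_1)-C(\om_2)=4\bar q$, so $\bar q>0$ by (H2). Moreover $C(\om_1)=\bar a+\bar z$ and $b(\om_1,\om_1)=2\bar q+2\bar z$. From \eqref{pairing} and $C(-\al_k)=0$ we get $C(\eps_{k+1})=C(\eps_k)-2\bar q$ and $b(\om_k,\eps_{k+1})=2k\bar z$. Therefore
$$C(\om_k)=k\bar a+k^2\bar z-k(k-1)\bar q.$$
In the self-dual case, \eqref{pairing} also gives $b(\om_k,\om_k^*)=2k\bar q$. In the other case, the skein relation shows that $c^2_{Y,Y^*}-z^{-2}$ factors through $\1$. Hence $b(\om_k,\om_k^*)=k^2b(\om_1,\om_1^*)=-2k^2\bar z$. As $\om_k+\om_k^*$ is a defect, (H2) gives in both cases
$$0<C(\om_k+\om_k^*)\le2k\bar a-2k(k-2)\bar q.$$
So $\bar a>(k-2)\bar q$ for every $k$. Thus $\bar q$ and $\bar a$ are linearly independent, and Theorem \ref{known} applies to $\Sk$.

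\emph{Fullness.} Let $X$ be simple in $\Sk$ with $\Hom(\1,FX)\ne0$. Then $C(X)=0$. In the Kauffman case this forces $X=\1$.

In the HOMFLY case, let $N$ and $\delta$ be as in Theorem \ref{known}(a). Working modulo $\Q\bar q$, we have $\delta^2\bar z+N\bar a\equiv0$. Since $Y$ is a summand of $F(X\otimes Y)$, some simple summand of $X\otimes Y$ has the same twist as $Y$. So
$$(\delta+1)^2\bar z+(N\pm1)\bar a\equiv\bar z+\bar a,$$
that is, $\delta\bar z\equiv0$ or $\bar a$. Using $Y^*$ instead gives $-\delta\bar z\equiv0$ or $\bar a$. Hence $\delta\bar z\equiv0$. Then $N=0$, and again $X=\1$.

By semisimplicity and rigidity, $F$ is fully faithful. Since $Y$ and $Y^*$ generate $\Ca_B$, it is an equivalence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We take the subcategories $\Ca_B$, where $\Ca_0$ belongs to the finite components. The braiding makes the tensor product a monoidal functor from their Deligne product to $\Ca$. By \eqref{simple} it is bijective on simple objects, so it is an equivalence. The same formula shows that the double braidings in (a) are scalars. Part (b) is Proposition \ref{weyl} applied to $\Ca_0$, and part (c) is Proposition \ref{identify}. \qed

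\subsection{Application to interpolation}
Theorem \ref{main} leaves only two kinds of growth. Either $\Ca=\Ca_0$, and $\dim\End(V^{\otimes n})$ grows at most exponentially for every $V$. Or $\Ca$ contains an object $Y$ for which this dimension is $n!$ or $(2n-1)!!$. The braid group then acts on $Y^{\otimes n}$ by the path representations of the Hecke or BMW algebras.

The next statement applies to objects whose tensor square has the shape of that of the smallest representation of $G_2$, $F_4$ or $E_8$.

\begin{corollary}\label{series}
Let $\Ca$ be as in Theorem \ref{main}. Let $V$ be a simple self-dual object such that $V\subset V\otimes V$ and $\dim\End(V\otimes V)\le5$. Then $V$ lies in $\Ca_0$. So the category generated by $V$ has the fusion rules of an ordinary semisimple group.
\end{corollary}

\begin{proof}
Each tensor factor of $V$ satisfies the same hypotheses. So it suffices to exclude $V\neq\1$ in a skein category. In a Kauffman category, $V$ has an even number $N\ge2$ of boxes. Then $V\otimes V$ contains $\1$, both diagrams with two boxes, and at least three diagrams with $2N$ boxes. In a HOMFLY category, $V$ is labelled by a pair $(\la,\la)$. Then $V\otimes V$ contains $\1$, the pair of single boxes, and at least four pairs with $4|\la|$ boxes in all. In both cases $\dim\End(V\otimes V)\ge6$.
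\end{proof}

\begin{remark}
1. For $\Ca_0$, the theorem leads back to the reconstruction problem with prescribed fusion rules. For special linear groups, symplectic groups and $G_2$ see \cite{KW,TW,MW2}. We have not addressed that problem here.

2. The assumption on the number of components is essential to our proof only in Proposition \ref{infinity}, where finitely many infinite components would suffice. We do not know whether it is automatic for finitely generated categories.

3. Some condition on the twist is necessary. Deligne's category ${\rm Rep}(S_t)$ at generic $t$ satisfies (H1), with the same labels as a Kauffman category, but it is not on our list.

4. Our axioms exclude roots of unity, skein categories with $\bar a\in\Q\bar q$, and monoids of weights which are not free, such as that of the adjoint part of a HOMFLY category. We also do not know whether a suitably generic twist by itself forces the existence of leading terms as in (H1).
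\end{remark}

\end{document}
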